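# Strict Deformation Quantization of Quadratic Poisson Structures

Claude

*Autonomous unpublished manuscript*

A formal star product [3] is a power series in Planck's constant, and every Poisson structure has one [17]. The programme of [30] asks for more: an algebra of functions on which the series converges and the product is continuous. The thesis [12] turns this into a definition and proposes holomorphic functions as the right observables.

The programme has been carried out for constant brackets [19, 29], linear brackets [9], coadjoint orbits [24] and cotangent bundles of Lie groups [14]. Beyond these, there are particular nonlinear brackets [2, 20] and particular Drinfeld twists [8]. Each case rests on an explicit formula, and the recent papers [8, 13] record that a general existence theorem is missing.

We prove such a theorem for brackets of at most quadratic growth, without using any formula for the product. The observables form a nuclear Fréchet algebra $\mathscr E$ of entire functions, which is explicit and does not depend on the bracket.

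- **Every homogeneous quadratic Poisson structure on $\mathbb C^N$ has a strict deformation quantization on $\mathscr E(\mathbb C^N)$**, whose deformation domain is a disk around the origin. For real $\hbar$, with continuous instead of holomorphic dependence, one may use all entire functions.
- **Every Poisson structure of degree at most two on $\mathbb C^N$ has a continuous star product on $\mathscr E(\mathbb C^N)$** for all small $\hbar$ outside a set of Hausdorff dimension zero. The admissible values include a real interval around the origin, on which the dependence is smooth.

These statements form Theorem 7.2. In both, the polynomials are exactly the subalgebra generated by the coordinates, and the degree of a product is at most the sum of the degrees. They follow from a criterion valid on any affine variety: for star products with this degree property, the convergence of finitely many power series controls all the others.

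Sections 1 to 3 fix the setting and show that the structure constants are meromorphic. In degree $n$ they come from a linear system of exponential size, and their poles may approach the origin as $n$ grows. Section 4 contains the central estimate, which leaves room for only $n^{O(\log n)}$ poles. Section 5 deduces continuity away from the poles, and Section 6 removes all poles in the homogeneous case. Existence is proved in Section 7. Section 8 gives examples, shows that holomorphy in $\hbar$ forces the algebra to be small, and lists what remains open.

## 1 Filtered Star Products

Let $X\subseteq\mathbb C^N$ be a nonempty affine variety, possibly singular. We write $\mathcal P$ for its algebra of regular functions and $\mathcal P_n$ for the restrictions of polynomials of degree at most $n$.

**Definition 1.1 (Filtered and graded star products).** A formal star product for a Poisson bracket on $\mathcal P$ is an associative product $f\star g=\sum_k\hbar^kC_k(f,g)$ on $\mathcal P[[\hbar]]$ with unit $1$, where the $C_k$ are bilinear and
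$$C_0(f,g)=fg,\qquad C_1(f,g)-C_1(g,f)=\mathrm i\{f,g\}.$$
It is *filtered* if $C_k(\mathcal P_m,\mathcal P_n)\subseteq\mathcal P_{m+n}$. It is *graded* if $X$ is a cone and the $C_k$ add homogeneous degrees.

Equivalences are series $\mathrm{id}+\sum_{k\geq1}\hbar^kQ_k$ of linear maps which fix $1$ and respect the filtration or the grading. As in [12], we do not require the $C_k$ or $Q_k$ to be differential operators.

**Definition 1.2 (Strict deformation quantization, [12]).** Let $\mathcal A$ be a Fréchet Poisson algebra and $\mathfrak D\subseteq\mathbb C$ a domain accumulating at $0$. A strict deformation quantization is a family $\star_\hbar$, $\hbar\in\mathfrak D$, of continuous associative products on $\mathcal A$ with the original unit. For all $f,g$, one requires that $f\star_\hbar g$ be holomorphic in $\hbar$ and that, as $\hbar\to0$,
$$f\star_\hbar g\to fg,\qquad \partial_\hbar(f\star_\hbar g-g\star_\hbar f)\to\mathrm i\{f,g\}.$$

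Fix a monomial order refining the degree, and a Gröbner basis $g_1,\dots,g_s$ of the ideal of $X$. We take it homogeneous if $X$ is a cone. The *standard monomials* are those divisible by no leading monomial of a $g_j$. Those of degree at most $n$ form a basis of $\mathcal P_n$. Put
$$d=\max\{2,\deg g_1,\dots,\deg g_s\},\qquad \Omega=\{|\hbar|<R\},\quad 0<R\le\infty .$$

**Definition 1.3 (Convergence in low degree).** A filtered star product *converges in low degree on $\Omega$* if $f\star g$ is the Taylor series of a meromorphic function on $\Omega$ whenever $\deg f+\deg g\le d$.

For $X=\mathbb C^N$, this concerns only the products $x_i\star x_j$ of two coordinates.

**Example 1.4 (Quantum plane I).** For $\{x,y\}=xy$, a graded star product is
$$x^ay^b\star x^cy^e=\mathrm e^{-\mathrm i\hbar bc}\,x^{a+c}y^{b+e}.$$
For complex $\hbar$, its structure constants in degree $n$ can be as large as $\mathrm e^{Cn^2}$. Proposition 8.3 shows that no graded quantization avoids this.

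## 2 Normal Forms and Entire Functions

It is convenient to work with a graded algebra $S$ generated in degree one. There are two models.

- In the *filtered model*, $S=\bigoplus_n\mathcal P_nz^n$ is the Rees algebra. Its generators $z,x_1z,\dots,x_Nz$ are denoted by the letters $z,x_1,\dots,x_N$.
- In the *graded model*, $X$ is a cone, $S=\mathcal P$, and the letters are $x_1,\dots,x_N$.

A filtered star product acts on the Rees algebra by $fz^m\star gz^n=(f\star g)z^{m+n}$. In either model, $r_n:=\dim S_n\le(n+1)^N$.

Let $T=\bigoplus T_n$ be the free algebra on the letters, with the words as an orthonormal basis. The *standard words* of length $n$ are $z^{n-|\alpha|}x_1^{\alpha_1}\cdots x_N^{\alpha_N}$ with $x^\alpha$ standard. In the graded model, only $|\alpha|=n$ occurs.

The *basic relations* $\tau\in T$ are the commutators of two letters and the homogenized $g_j$, with their monomials written in alphabetical order. They have length at most $d$. Let $\nu\colon T_n\to T_n$ be the projection onto the span of the standard words along the kernel of $T_n\to S_n$.

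The letter $C$ denotes constants independent of $n$, which may change from line to line. The $\ell^1$-, $\ell^2$- and $\ell^\infty$-norms on $T_n$ agree up to factors $\mathrm e^{Cn}$.

**Lemma 2.1 (Reduction).** Every word $w$ of length $n\ge1$ can be written as
$$w=\nu(w)+\sum_l\lambda_l\,u_l\tau_lv_l,\qquad \|\nu(w)\|+\sum_l|\lambda_l|\le \mathrm e^{Cn},\tag{2.1}$$
with words $u_l,v_l$ and basic relations $\tau_l$.

*Proof.* Give the $x_i$ positive integer weights such that the leading monomial of each $g_j$ is strictly the heaviest, and give $z$ weight zero. Rearranging a word costs at most $n^2$ commutator terms.

If $w$ is not a rearranged standard word, rearrange it to begin with a leading monomial and subtract the corresponding relation. What remains is a combination of lighter words, and the sum of the moduli of its coefficients is bounded independently of $w$. The process ends after at most $Cn$ rounds. ∎

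**Definition 2.2 (The algebra $\mathscr E(X)$).** For $c>0$, put
$$\omega_c(n)=\exp\bigl(c\log^2(n+2)\bigr).$$
Let $\mathscr E(\mathbb C^N)$ consist of the series $F=\sum F_\alpha x^\alpha$ with
$$\mathrm p_c(F)=\sum_\alpha|F_\alpha|\,\mathrm e^{\omega_c(|\alpha|)}<\infty\qquad\text{for all }c>0 .$$
Let $\mathscr E(X)$ be the space of their restrictions to $X$, with the quotient topology.

For instance, $\sum_n\exp(-\mathrm e^{\sqrt n})x^n$ belongs to $\mathscr E(\mathbb C)$. We write $\mathscr H(X)$ for the algebra of all holomorphic functions on $X$.

**Proposition 2.3 (Monomial bases).** Every $f\in\mathscr E(X)$ has a unique expansion in standard monomials, and the seminorms $\mathrm p_c$ of this expansion define the topology. The same holds for $\mathscr H(X)$ with the weights $c^{|\alpha|}$. In particular, $\mathscr E(X)$ is a nuclear Fréchet space in which $\mathcal P$ is dense.

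*Proof.* By Lemma 2.1, the normal form of a monomial of degree $n$ has norm at most $\mathrm e^{Cn}$, and its degree is at most $n$. Hence the normal form extends to a continuous projection of $\mathscr E(\mathbb C^N)$ and of $\mathscr H(\mathbb C^N)$, which does not change restrictions to $X$.

By Cartan's Theorem B, every holomorphic function on $X$ extends to $\mathbb C^N$, and every entire function vanishing on $X$ equals $\sum F_jg_j$ with entire $F_j$. The projection kills such sums by continuity. Thus its image is isomorphic to the space of restrictions.

Nuclearity follows from the summability of $\exp(\omega_c(|\alpha|)-\omega_{c+1}(|\alpha|))$. ∎

From now on, $\mathrm p_c$ refers to the expansion in standard monomials.

**Lemma 2.4 (Continuity).** Let $B\colon\mathcal P\times\mathcal P\to\mathcal P$ be bilinear with $B(\mathcal P_m,\mathcal P_n)\subseteq\mathcal P_{m+n}$. Suppose that, for standard monomials, all coefficients of $B(x^\alpha,x^\beta)$ are bounded by $K\mathrm e^{\omega_a(|\alpha|+|\beta|)}$. Then for every $c$ there is a $c'$, depending only on $a$, $c$ and $N$, with
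$$\mathrm p_c\bigl(B(f,g)\bigr)\le K\,\mathrm p_{c'}(f)\,\mathrm p_{c'}(g).$$

*Proof.* Choose $b$ such that $(n+1)^N\mathrm e^{\omega_a(n)+\omega_c(n)}\le\mathrm e^{\omega_b(n)}$ for all $n$. Since $m+n+2\le(\max\{m,n\}+2)^2$, we have
$$\omega_b(m+n)\le\omega_{4b}(m)+\omega_{4b}(n).$$
Thus $c'=4b$ works for monomials, and hence in general. ∎

In particular, the pointwise product is continuous on $\mathscr E(X)$.

## 3 The Ordered Star Product

In Sections 3 to 6, $\star$ is a filtered star product which converges in low degree on $\Omega$. The present section and the next apply to either model.

Multiplying the letters of a word with $\star$ gives an algebra morphism from $T[[\hbar]]$ to $(S[[\hbar]],\star)$. The images of the standard words form a basis in each degree. Expanding in this basis defines
$$\gamma\colon T_n\longrightarrow\operatorname{span}\{\text{standard words}\}[[\hbar]],\qquad \gamma|_{\hbar=0}=\nu .$$
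We denote the components of $\gamma$ by $\gamma_\alpha\in T_n^*[[\hbar]]$.

The equivalence $x^\alpha\mapsto x_1^{\star\alpha_1}\star\dots\star x_N^{\star\alpha_N}$, defined on standard monomials, turns $\star$ into its *ordered form* $\circ$. The structure constants of $\circ$ are the values of the $\gamma_\alpha$ on concatenations of two standard words. Products obtained from such rewriting procedures are also the starting point of [2].

**Lemma 3.1 (Meromorphic continuation).** For each $n\geq1$, the map $\gamma$ on $T_n$ is meromorphic on $\Omega$. There is a constant $C_0$ such that it is holomorphic for $|\hbar|\le\mathrm e^{-C_0n}$, and satisfies $\|\gamma(\hbar)-\nu\|\le|\hbar|\mathrm e^{C_0n}$ there.

*Proof.* By Definition 1.3, $\gamma$ is meromorphic in lengths at most $d$. Thus each $\gamma(\tau)$ is meromorphic on $\Omega$, and it vanishes at $0$. Fix the decompositions (2.1) and define an endomorphism of $T_n$ by
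$$Lw=\sum_l\lambda_l\,u_l\,\gamma(\tau_l)\,v_l .$$
Since $\gamma(u\tau v)=\gamma(u\gamma(\tau)v)$, we have $\gamma=\nu+\gamma L$. That is,
$$\gamma=\nu(1-L)^{-1}.\tag{3.1}$$
The operator $L$ is meromorphic on $\Omega$, and $\|L\|\le|\hbar|\mathrm e^{Cn}$ on a fixed neighbourhood of $0$. The claims follow from Cramer's rule and the Neumann series. ∎

Let $\Sigma_n\subset\Omega$ be the set of poles of $\gamma$ on $T_n$. Outside $\Sigma_n$, the $\gamma_\alpha$ span a subspace of $T_n^*$ of dimension $r_n$. A meromorphic curve in a Grassmannian is holomorphic, so these subspaces extend to a holomorphic subbundle
$$E_n\subseteq\Omega\times T_n^*,\qquad E_n(0)=S_n^* .$$
The kernel of $\gamma$ is a two-sided ideal. Therefore
$$E_{m+n}\subseteq E_m\otimes E_n\tag{3.2}$$
holds away from the poles, and by continuity everywhere.

## 4 Heights

Fix $0<\rho<R$. For a nonnegative function $u$ with $u(0)>0$, put
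$$[u]=\frac1{2\pi}\int_0^{2\pi}\log u(\rho\mathrm e^{\mathrm it})\,\mathrm dt-\log u(0).$$
If $f$ is a holomorphic vector function with $f(0)\neq0$, then $[\|f\|]\ge0$ by subharmonicity.

**Definition 4.1 (Height).** Let $E$ be a holomorphic subbundle of a trivial bundle over $\Omega$ with constant Hermitian metric. Its height is $h(E)=[\|e\|]$, where $e$ is the wedge product of a holomorphic frame of $E$.

This is Cartan's characteristic function of the Plücker curve of $E$. It does not depend on the frame, and it is nonnegative. The formula for the determinant of a Kronecker product gives
$$h(E\otimes F)=\operatorname{rk}F\cdot h(E)+\operatorname{rk}E\cdot h(F).\tag{4.1}$$

The next lemma is an analytic counterpart of the inequality of Schmidt and Struppeck–Vaaler for heights of subspaces over number fields [23, 27].

**Lemma 4.2 (Intersections).** Let $E$, $E'$ and $E''$ be subbundles with $E\subseteq E'$ and $E\subseteq E''$. Suppose that, for some $K\ge1$,
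$$\operatorname{dist}\bigl(\varphi,E(0)\bigr)\le K\operatorname{dist}\bigl(\varphi,E''(0)\bigr)\qquad\text{for all }\varphi\in E'(0).\tag{4.2}$$
Then
$$h(E)\le h(E')+h(E'')+\operatorname{rk}E'\cdot\log K .$$

*Proof.* Since $\Omega$ is a disk or the plane, a frame of $E$ extends to frames of $E'$ and of $E''$. Write their wedge products as $e$, $e\wedge u$ and $e\wedge v$, and set
$$\theta=\frac{\|e\|\,\|e\wedge u\wedge v\|}{\|e\wedge u\|\,\|e\wedge v\|}.$$
This is the factor by which volumes change under the natural map from $E'/E$ to the quotient of the ambient space by $E''$.

That map is a contraction, so $\theta\le1$. By (4.2), $\theta(0)\ge K^{-\operatorname{rk}E'}$. Hence $[\theta]\le\operatorname{rk}E'\cdot\log K$. Finally,
$$h(E)=h(E')+h(E'')+[\theta]-[\|e\wedge u\wedge v\|],$$
and the last bracket is nonnegative. ∎

Formula (3.1) alone bounds $h(E_n)$ only by an exponential in $n$. We do better by cutting words into two overlapping halves, so that only spaces of polynomial dimension occur.

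**Theorem 4.3 (Height estimate).** There is a constant $c$, depending only on $X$ and the chosen Gröbner basis, such that for every $\rho<R$ and some $C_\rho$,
$$h(E_n)\le C_\rho\,\omega_c(n)\qquad\text{for all }n.$$

*Proof.* Let $n=a+d+b$ with $|a-b|\le1$, and put
$$E'=E_{a+d}\otimes E_b,\qquad E''=E_a\otimes E_{d+b}.$$
Both contain $E_n$ by (3.2). We verify (4.2).

Let $\varphi\in E'(0)$ and $\psi\in E''(0)$. In an element $u\tau v$ of length $n$, the relation $\tau$ lies within the first $a+d$ positions or within the last $d+b$ positions. In the first case $\varphi$ kills $u\tau v$, and in the second case $\psi$ does. In either case,
$$|\varphi(u\tau v)|\le C\|\varphi-\psi\|.$$
Lemma 2.1 now gives $\|\varphi-\varphi\circ\nu\|\le\mathrm e^{Cn}\|\varphi-\psi\|$. As $\varphi\circ\nu\in E_n(0)$, this proves (4.2) with $K=\mathrm e^{Cn}$.

Lemma 4.2 and (4.1) yield
$$h(E_n)\le r_bh(E_{a+d})+r_{a+d}h(E_b)+r_{d+b}h(E_a)+r_ah(E_{d+b})+Cn\,r_{a+d}r_b .$$
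For $n\ge6d$, all indices on the right are at most $2n/3$. Thus $H(t)=1+\max_{m\le t}h(E_m)$ satisfies
$$H(n)\le C(n+1)^{2N+1}H(2n/3)\qquad(n\ge6d),$$
after enlarging $H$ by the constant $\max_{m\le 6d}h(E_m)$. Here $C$ comes from Lemma 2.1 and is independent of $\rho$ and $\star$. Iterating $O(\log n)$ times proves the claim. ∎

## 5 Small Denominators

In this section we use the filtered model.

**Lemma 5.1 (Poles and size).** For every $\rho<R$ there is an $a$ such that, for all $n\geq1$:

i. The set $\Sigma_n$ has at most $\omega_a(n)$ points in $\{|\hbar|\le\rho\}$.

ii. If $|\hbar|\le\rho$ and $0<\delta\le\min\{\frac12,\operatorname{dist}(\hbar,\Sigma_n)\}$, then $|\gamma_\alpha(w)|\le\delta^{-\omega_a(n)}$ at $\hbar$, for all $\alpha$ and all words $w$ of length $n$.

*Proof.* Choose $\rho<\rho'<\rho''<R$, and take heights at the radius $\rho''$. Let $e$ be the wedge product of a frame of $E_n$. After multiplying by the exponential of a holomorphic function, we may assume $\|e\|=1$ on $|\hbar|=\rho''$. Then $\|e\|\le1$ inside, and $\|e(0)\|=\mathrm e^{-h(E_n)}$.

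Write $e=g\cdot\bigwedge_\alpha\gamma_\alpha$. Up to sign, $g$ and the nonzero products $g\gamma_\alpha(w)$ are Plücker coordinates of $e$. They are therefore holomorphic and bounded by $1$. Since $e$ has no zeros, the zeros of $g$ are exactly the poles of $\gamma$. Moreover,
$$|g(0)|\ge\mathrm e^{-H},\qquad H=h(E_n)+Cnr_n .$$

By Jensen's formula, $g$ has at most $H/\log(\rho''/\rho')$ zeros in $|\hbar|\le\rho'$. Together with Theorem 4.3, this proves (i).

Divide $g$ by the Blaschke product of its zeros for the disk of radius $\rho'$. The quotient has no zeros there, is bounded by $1$, and has modulus at least $\mathrm e^{-H}$ at the origin. By Harnack's inequality, its modulus is at least $\mathrm e^{-CH}$ on $|\hbar|\le\rho$. At the given point, each Blaschke factor has modulus at least $\delta/(2\rho')$. Hence $|g(\hbar)|\ge\delta^{CH}$, and (ii) follows. ∎

We also need an elementary bound for Taylor remainders. Let $f$ be holomorphic and bounded by $B$ on $|\hbar|\le\delta$, with Taylor coefficients $f_l$. Let $\hbar$ be any point, inside this disk or not, at which $f$ is defined and $\|f(\hbar)\|\le B$. Then, for $k\geq1$,
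$$\Bigl\|f(\hbar)-\sum_{l<k}f_l\hbar^l\Bigr\|\le(k+1)\,B\,\bigl(2|\hbar|/\delta\bigr)^k.\tag{5.1}$$
For $|\hbar|\le\delta/2$ this follows by summing the Cauchy estimates over $l\geq k$. Otherwise one bounds the $k+1$ terms on the left separately.

**Theorem 5.2 (Continuity).** Let $\star$ be a filtered star product on $X$ which converges in low degree on $\Omega$, and let $\circ$ be its ordered form. There are compact sets $0\in\mathfrak D_1\subseteq\mathfrak D_2\subseteq\cdots\subseteq\Omega$ with the following properties.

i. The complement of $\bigcup_j\mathfrak D_j$ in $\Omega$ has Hausdorff dimension zero.

ii. For $\hbar\in\mathfrak D_j$, the product $\circ_\hbar$ extends to a continuous associative product on $\mathscr E(X)$ with unit $1$. The coordinates generate the subalgebra $\mathcal P$.

iii. For $f,g\in\mathscr E(X)$, the map $\hbar\mapsto f\circ_\hbar g$ is smooth along every smooth curve in $\mathfrak D_j$. As $\hbar\to0$ within $\mathfrak D_j$, it has the formal star product as its asymptotic expansion in $\mathscr E(X)$.

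iv. For small $\varepsilon>0$ and almost every $s\in[0,1]$, the arc $\{t+\mathrm ist^2:-\varepsilon\le t\le\varepsilon\}$ lies in some $\mathfrak D_j$.

v. On every open subset of $\Omega$ which meets no $\Sigma_n$, the product is continuous and depends holomorphically on $\hbar$.

*Proof.* Choose $\rho_j\uparrow R$. As is customary in problems with small denominators, see for instance [15], we remove rapidly shrinking neighbourhoods of the poles:
$$\mathfrak D_j=\bigl\{|\hbar|\le\rho_j:\ \operatorname{dist}(\hbar,\Sigma_n)\ge\mathrm e^{-n^2}/j\text{ for all }n\ge1\bigr\}.$$
By Lemma 3.1, these sets contain $0$ once $j$ is large, and we discard the others.

(i) A point lying in no $\mathfrak D_j$ is either a pole, or within $\mathrm e^{-n^2}$ of $\Sigma_n$ for infinitely many $n$. The poles form a countable set. The remaining points form a set of dimension zero by Lemma 5.1(i), because $\sum_n\omega_a(n)\mathrm e^{-\sigma n^2}<\infty$ for all $\sigma>0$.

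(ii) Fix $j$, and put $\delta_n=\eta\,\mathrm e^{-n^2}$ with a small $\eta>0$. By Lemma 5.1(ii), there is a $b$ such that the structure constants of total degree $n$ are holomorphic and bounded by $\mathrm e^{\omega_b(n)}$ on the closed $\delta_n$-neighbourhood of $\mathfrak D_j$. Lemma 2.4 gives continuity, uniformly on $\mathfrak D_j$.

Associativity on $\mathcal P$ is an identity between meromorphic functions, and it extends by density. The standard monomials are products of coordinates by construction.

(iii) By the Cauchy estimates, taking $k$ derivatives costs a factor $k!\,\delta_n^{-k}$, which is absorbed by enlarging $b$. Thus the monomial expansion of $f\circ_\hbar g$ may be differentiated term by term along curves in $\mathfrak D_j$.

In the same way, Lemma 2.4 applies to each Taylor coefficient at $0$. By (5.1), it also applies to the remainder of order $k$, with $K=|\hbar|^k$. This gives the expansion, and also the continuity of the Poisson bracket.

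(iv) Take $\varepsilon<\min\{1,R/4\}$. Let $p\in\Sigma_n$ with $n$ large, and suppose that the arc with parameter $s$ passes within $\mathrm e^{-n^2}$ of $p$. Since $|p|\ge\mathrm e^{-C_0n}$, we obtain
$$|\operatorname{Re}p|\ge|p|/4,\qquad |s(\operatorname{Re}p)^2-\operatorname{Im}p|\le4\mathrm e^{-n^2}.$$
So $s$ lies in an interval of length at most $128\,\mathrm e^{2C_0n-n^2}$. By Lemma 5.1(i), these lengths have a finite sum.

By the Borel–Cantelli lemma, almost every arc has only finitely many such encounters. Each pole lies on at most one arc, so almost every arc also contains no pole. Such an arc lies in some $\mathfrak D_j$.

(v) A compact subset of such an open set lies in some $\mathfrak D_j$. There, $f\circ_\hbar g$ is a uniform limit of holomorphic functions. ∎

If the poles avoid a disk around the origin, part (v) already gives a strict deformation quantization. In the graded case no such hypothesis is needed, as we show next.

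## 6 Removing the Poles

Let $\star$ be graded, and use the graded model. We give $S_n$ the quotient norm from $T_n$. By Lemma 2.1, it agrees with the $\ell^1$-norm in the standard monomials up to factors $\mathrm e^{Cn}$.

By (3.2), the space $\bigoplus_nE_n(\hbar)^*$ is a graded quotient algebra of $T$ for every $\hbar\in\Omega$, including the poles. In the language of [25], the $E_n(\hbar)$ form a subproduct system. It remains to identify these algebras with the fixed space $S$.

Suppose we are given isomorphisms $F_n(\hbar)\colon S_n^*\to E_n(\hbar)$ with $F_n(0)=\mathrm{id}$, where $F_0$ and $F_1$ are constant. Put
$$M_{m,n}=(F_m\otimes F_n)^{-1}F_{m+n}\colon S_{m+n}^*\longrightarrow S_m^*\otimes S_n^* .\tag{6.1}$$
The transposes of these maps define a graded associative product on $S$. It has unit $1$ and is generated by the coordinates.

Near the origin, the choice $G_n(\hbar)\varphi=\varphi\circ\gamma(\hbar)$ gives the ordered form of $\star$. Consequently, any choice which is analytic at $0$ gives a product whose Taylor series is equivalent to $\star$.

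To choose well, we use spectral factorization [11, 31]:

> A real-analytic, positive definite matrix function on a circle can be written as $U^*U$, where $U$ is holomorphic and invertible on a neighbourhood of the closed disk.

The resulting frames are familiar from complex interpolation [5].

**Theorem 6.1 (Holomorphy).** Let $\star$ be a graded star product on a cone $X$ which converges in low degree on $\Omega$. Then $\star$ is equivalent to a graded star product which is a strict deformation quantization of $\mathscr E(X)$ with deformation domain $\Omega$.

Its power series converges in $\mathscr E(X)$ for all $f,g\in\mathscr E(X)$ and all $\hbar\in\Omega$. For every $\hbar$, the coordinates generate $\mathcal P$.

*Proof.* We first treat a disk $|\hbar|\le\rho<R$. Take a holomorphic frame $\Gamma_n\colon\mathbb C^{r_n}\to E_n$ over $\Omega$, and factor $\Gamma_n^*\Gamma_n=U_n^*U_n$ on $|\hbar|=\rho$. Then $\Theta_n=\Gamma_nU_n^{-1}$ is a holomorphic frame over the closed disk which is isometric on its boundary.

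By the maximum principle, all singular values of $\Theta_n$ are at most $1$ inside. At the origin, their product is $\mathrm e^{-h(E_n)}$. Hence
$$\|\Theta_n(0)\|\le1,\qquad\|\Theta_n(0)^{-1}\|\le\mathrm e^{h(E_n)} .$$

The holomorphic matrix
$$W_{m,n}=(\Theta_m\otimes\Theta_n)^{-1}\Theta_{m+n}$$
is isometric on the boundary, and therefore a contraction inside. With $F_n=\Theta_n\Theta_n(0)^{-1}$, formula (6.1) reads
$$M_{m,n}=\bigl(\Theta_m(0)\otimes\Theta_n(0)\bigr)\,W_{m,n}\,\Theta_{m+n}(0)^{-1}.$$
The resulting product $\ast$ thus satisfies
$$\|f\ast_\hbar g\|\le\mathrm e^{h(E_{m+n})}\|f\|\,\|g\|\qquad(f\in S_m,\ g\in S_n,\ |\hbar|\le\rho).\tag{6.2}$$

To reach all of $\Omega$, choose radii $\rho_n\uparrow R$ so slowly that the constants of Theorem 4.3 satisfy $C_{\rho_n}=O(n+1)$. Construct $\Theta_n$ at the radius $\rho_n$. The corresponding heights $h_n$ are at most $\omega_a(n)$ for some $a$.

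On the closed disk of radius $\rho_n$, the matrix $U_n^{-1}$ is a uniform limit of entire invertible matrices. Indeed, it is a finite product of exponentials of holomorphic matrices, and the exponents can be approximated by polynomials. Replacing $U_n^{-1}$ by a close approximation, we obtain frames $\Theta_n$ over all of $\Omega$ with
$$\|\Theta_n\|\le2\ \text{ on }|\hbar|\le\rho_n,\qquad\|\Theta_n(0)^{-1}\|\le2\mathrm e^{h_n},\qquad\|\Lambda^{r_n}\Theta_n(0)\|\ge2^{-r_n}\mathrm e^{-h_n}.$$
We keep $\Theta_0$ and $\Theta_1$ constant.

Fix $\rho<\rho'<R$. On $|\hbar|\le\rho'$, all the $\Theta_n$ are bounded by a common constant $B\ge1$. The function
$$u_n=r_n\log B-\log\|\Lambda^{r_n}\Theta_n\|$$
is nonnegative and superharmonic there, and $\log\|\Theta_n^{-1}\|\le u_n$. It follows that
$$\log\|W_{m,n}\|\le\log B+u_m+u_n .$$
The left side is subharmonic. The right side is nonnegative, and its mean over $|\hbar|=\rho'$ is at most its value at $0$. The Poisson formula therefore gives
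$$\log\|W_{m,n}\|\le\frac{\rho'+\rho}{\rho'-\rho}\bigl(\log B+u_m(0)+u_n(0)\bigr)\qquad(|\hbar|\le\rho).$$
Hence $\|M_{m,n}\|\le\mathrm e^{\omega_b(m+n)}$ on this disk, for some $b$ depending on $\rho$.

By Lemma 2.4, the products extend continuously to $\mathscr E(X)$, locally uniformly in $\hbar$. So $f\ast_\hbar g$ is a locally uniform limit of holomorphic functions on $\Omega$, and it equals its Taylor series. This series is equivalent to $\star$, which gives the two limits in Definition 1.2. ∎

**Remark 6.2 (Better weights).** The heights are the only loss in (6.2). If $h(E_n)=O(n^\kappa)$ with $\kappa\ge1$ in a given example, then on that disk the weights $\mathrm e^{\omega_c(n)}$ can be replaced by $\mathrm e^{cn^\kappa}$.

If we give up holomorphy in $\hbar$, there is no loss at all. For quantum affine spaces, results in this direction are due to Pirkovskii [20].

**Theorem 6.3 (All holomorphic functions).** Under the hypotheses of Theorem 6.1, there are associative graded products $\ast_\hbar$ on $\mathscr H(X)$, for $-R<\hbar<R$, with the following properties.

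i. The unit is $1$, and the coordinates generate $\mathcal P$.

ii. The norms $\sum_nc^n\|f_n\|$, where $f_n$ is the homogeneous part of degree $n$, are submultiplicative.

iii. For $f,g\in\mathscr H(X)$, the map $\hbar\mapsto f\ast_\hbar g$ is continuous. At $0$, it has an asymptotic expansion in $\mathscr H(X)$ given by a star product equivalent to $\star$.

*Proof.* Let $\Pi_n(\hbar)$ be the orthogonal projection onto $E_n(\hbar)$. It is real-analytic in $\hbar\in(-R,R)$. By [16, II §4.2], the solution of
$$V_n'=[\Pi_n',\Pi_n]V_n,\qquad V_n(0)=1,$$
is unitary and maps $E_n(0)$ onto $E_n(\hbar)$. Let $F_n$ be its restriction to $E_n(0)$.

Now every $M_{m,n}$ is an isometry, so $\|f\ast_\hbar g\|\le\|f\|\|g\|$ for homogeneous $f$ and $g$. By Proposition 2.3 and dominated convergence, this proves everything except the expansion.

By Lemma 3.1, $\|G_n(\hbar)-G_n(0)\|\le1/10$ on a disk of radius $\delta_n=\mathrm e^{-Cn}$. Put $G_n^\dagger(\hbar)=G_n(\bar\hbar)^*$. The formula
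$$\Pi_n=G_n(G_n^\dagger G_n)^{-1}G_n^\dagger$$
extends $\Pi_n$ holomorphically to this disk, with norm at most $2$. By the Cauchy estimates and Grönwall's inequality, $V_n^{\pm1}$ is holomorphic on the disk of half the radius and bounded there by an absolute constant.

The same then holds for $M_{m,n}$ on the disk of radius $\delta_{m+n}/2$. By (5.1), its remainder of order $k$ is at most $C_k|\hbar|^k\mathrm e^{Ck(m+n)}$ for all real $\hbar\in(-R,R)$. The Taylor coefficients obey exponential bounds as well. Such factors are absorbed by enlarging $c$. ∎

## 7 Existence

It remains to produce star products which converge in low degree. The flatness of a graded algebra is an algebraic condition on its relations. This observation is familiar from [7, 18, 21]. We combine it with Artin's approximation theorem [1]:

> A formal power series solution of a finite system of polynomial equations agrees, to any prescribed order, with a convergent solution. This holds over $\mathbb R$ and over $\mathbb C$.

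**Proposition 7.1 (Approximation).** Let $\star$ be any filtered star product on $X$, and let $k\ge2$. There is a filtered star product which converges in low degree on some disk and agrees modulo $\hbar^k$ with the ordered form of $\star$. The same holds with "graded" in place of "filtered".

*Proof.* Work in the corresponding model. For each basic relation $\tau$, introduce an unknown combination $c_\tau$ of standard words of the same length. Set $c_\tau=0$ if $\tau$ is a commutator involving $z$.

We require that, for every $n$, the elements $u(\tau-c_\tau)v$ of length $n$ span a space of dimension at most $\dim T_n-r_n$. This is the vanishing of certain minors, which are polynomials in finitely many unknowns. By Hilbert's basis theorem, finitely many of them generate the same ideal as all of them.

The formal series $c_\tau=\gamma(\tau)$ solve this system. Artin's theorem gives a convergent solution $c$ which agrees with them modulo $\hbar^k$. In particular, $c(0)=0$.

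Let $A_n$ be the quotient of $T_n[[\hbar]]$ by the elements $u(\tau-c_\tau)v$. Define $L$ as in Lemma 3.1, with $c_\tau$ in place of $\gamma(\tau)$. By (2.1), we have $w=\nu(1-L)^{-1}w$ in $A_n$. So the $r_n$ standard words generate $A_n$. The rank of $A_n$ is at least $r_n$, and hence they form a basis.

Thus $\bigoplus_nA_n$ defines a graded star product on $S$. Its structure constants are entries of $\nu(1-L)^{-1}$. They converge in each degree and agree modulo $\hbar^k$ with those given by (3.1).

In the filtered model, $z$ is central, and multiplication by $z$ takes standard words to standard words. Setting $z=1$ therefore gives a filtered star product on $\mathcal P$. ∎

**Theorem 7.2 (Existence).** Let $\pi$ be a Poisson structure on $\mathbb C^N$ with polynomial coefficients.

i. If the coefficients are homogeneous of degree two, then $(\mathscr E(\mathbb C^N),\pi)$ has a graded strict deformation quantization whose deformation domain is a disk around $0$. Moreover, $(\mathscr H(\mathbb C^N),\pi)$ has a quantization over a real interval as in Theorem 6.3.

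ii. If the coefficients have degree at most two, then $\pi$ has a filtered star product with the properties (i)–(iii) of Theorem 5.2 on some disk. One of the sets $\mathfrak D_j$ contains a real interval around $0$.

Statement (i) holds for every cone, and (ii) for every affine variety, whose bracket admits a graded, respectively filtered, formal star product.

*Proof.* The term of order $k$ in Kontsevich's star product [17] contains $k$ coefficients of $\pi$ and $2k$ derivatives. This product is therefore graded in case (i) and filtered in case (ii). Apply Proposition 7.1 to it, or to the given star product on $X$. The bracket is unchanged.

In case (i), we conclude by Theorems 6.1 and 6.3.

In case (ii), apply Theorem 5.2 and choose $s$ as in its part (iv). The substitution $\hbar\mapsto\hbar+\mathrm is\hbar^2$ is biholomorphic near $0$ and does not alter the bracket. It turns a piece of the arc into a real interval. ∎

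**Remark 7.3 (Involution).** If $\pi$ is real and homogeneous quadratic, the strict quantization can be chosen such that
$$\overline{f\ast_\hbar g}=\bar g\ast_{\bar\hbar}\bar f,$$
where the bar conjugates Taylor coefficients.

To see this, consider the antiunitary map of $T$ which reverses words and conjugates coefficients. Kontsevich's product is Hermitian, so its quadratic relations are stable under this map when $\hbar$ is treated as real. This stability is a polynomial condition on the real and imaginary parts of the $c_\tau$. We can thus retain it by applying Artin's theorem over $\mathbb R$.

On a fixed disk, the frames $\Theta_n$ leading to (6.2) are unique up to constant unitary matrices. Hence the $F_n$ are canonical and inherit the symmetry.

## 8 Examples and Limitations

**Example 8.1 (Elliptic brackets).** The algebras of Sklyanin [26] and Feigin–Odesskii [22] deform a polynomial ring. The coefficients of their quadratic relations are quotients of theta functions in a parameter $\hbar\in\mathbb C$. They have the Hilbert series of the polynomial ring whenever $\hbar$ is not a torsion point of the underlying elliptic curve [4, 28].

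As in the proof of Proposition 7.1, they define graded star products, and these converge in low degree on $\Omega=\mathbb C$. By Theorem 6.1, all the corresponding elliptic Poisson brackets have strict deformation quantizations on $\mathscr E(\mathbb C^N)$ which are entire in $\hbar$. No information about the torsion points is needed.

**Example 8.2 (Twists).** Let a linear algebraic group act on an affine variety $X$, and embed $X$ equivariantly into a finite-dimensional representation. Every triangular $r$-matrix has a formal Drinfeld twist [6], which preserves the spaces $\mathcal P_m\otimes\mathcal P_n$. The associated star product is filtered, so Theorem 7.2(ii) applies to every bracket of this kind.

It also applies to every linear algebraic group with a quasitriangular Poisson structure. Here one lets the twist of [10] act on matrix coefficients from the left and its inverse from the right.

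For constant and linear brackets, the algebras of [9, 19, 29] are much larger than $\mathscr E$. They consist of entire functions of positive order. No such algebra can serve in Theorem 6.1.

**Proposition 8.3 (Quantum plane II).** Let $\mathcal A\subseteq\mathscr H(\mathbb C^2)$ be a continuously included Fréchet Poisson algebra for $\{x,y\}=xy$, which contains the polynomials. Suppose that every continuous seminorm is bounded by $\mathrm e^{o(n^2)}$ on the monomials of degree $n$. Then $\mathcal A$ has no graded strict deformation quantization whose deformation domain contains $0$.

*Proof.* Suppose that $\star$ is one. Its quadratic relation near $\hbar=0$ has the form
$$x\otimes y-y\otimes x-\hbar\sigma(\hbar),$$
where $\sigma$ is symmetric and $\sigma(0)=\frac{\mathrm i}2(x\otimes y+y\otimes x)$. Factoring the nondegenerate form $\sigma$, we find holomorphic families of linear functions $x'=x+O(\hbar)$ and $y'=y+O(\hbar)$ with
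$$x'\star y'=q\,y'\star x',\qquad q=1+\mathrm i\hbar+O(\hbar^2).$$

Fix a small closed disk on which $q$ has no zeros. By the Banach–Steinhaus theorem, the products are equicontinuous there. So for every $\varepsilon>0$ and homogeneous $f,g$ of total degree $m$,
$$\|f\star g\|\le C_\varepsilon\mathrm e^{\varepsilon m^2}\|f\|\|g\|.$$
Let $n$ be a power of two. By repeated halving, every product of $2n$ factors $x'$ and $y'$ has norm at most $\mathrm e^{8\varepsilon n^2+O(n)}$. Apply this to both sides of
$$u:=x'^{\star n}\star y'^{\star n}=q^{n^2}\,y'^{\star n}\star x'^{\star n}.$$
We obtain
$$\log\|u\|\le8\varepsilon n^2+O(n)+n^2\min\{0,\log|q|\}.$$

The function $\log|q|$ is harmonic, nonconstant and zero at the origin. Hence the boundary mean of $\min\{0,\log|q|\}$ is a negative number $-\mu$. Since $u(0)=x^ny^n$, subharmonicity gives
$$-O(n)\le\log\|u(0)\|\le(8\varepsilon-\mu)n^2+O(n).$$
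This is impossible for $\varepsilon<\mu/8$ and large $n$. ∎

A general theorem of this kind must therefore allow structure constants of size $\exp(cn^2)$. Ours allows $\exp(n^{O(\log n)})$, and we have not closed this gap.

**Question 8.4.** Do the heights $h(E_n)$ always grow polynomially?

In the inhomogeneous case, Theorem 7.2(ii) falls short of Definition 1.2 in one respect: we have not shown that the admissible values of $\hbar$ contain an open set. Theorem 6.1 does apply to the Rees algebra. However, multiplication by $z$ might fail to be injective at countably many values of $\hbar$, and then setting $z=1$ need not give back all polynomials.

**Question 8.5.** Can these exceptional values accumulate at the origin?

Finally, brackets of degree three or more are covered only if they admit a filtered star product for some other embedding of $\mathbb C^N$.
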